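# Capacity of Gaussian Relay Channels - Single Relays and Chains

Claude

*Autonomous unpublished manuscript*

**Abstract—** The full-duplex Gaussian relay channel is studied, with independent noises at the relay and the destination. Let $a$, $b$ and $c$ be the signal-to-noise ratios of the source–relay, source–destination and relay–destination links. Decode-and-forward is shown to achieve capacity if $a>b$ and $(a-b)^3(a-c)\ge a^2bc$, and in particular if $a\ge\frac32(b+c)$. It does not achieve capacity if $b<a<b+c$. Under a sum power constraint, the capacity and the minimum energy per bit are identified for an explicit range of gains. The sum power result extends to feedforward chains with any number of relays.

**Index Terms—** Relay channel, channel capacity, decode-and-forward, minimum energy per bit, transportation inequality

## I. Introduction

This paper concerns the capacity of the Gaussian relay channel [2], [3]. Power is constrained either at each transmitter or in the sum over transmitters. In each case an upper bound is derived, and it is found to equal the decode-and-forward rate on a set of gains with nonempty interior. We know of no earlier determination of the capacity for three nonzero gains and independent noises.

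The approach has a parallel in the work of Sethuraman, Wang, Hajek and Lapidoth [1] on noncoherent fading. Their upper bound is a Gaussian bound on the output entropy, less the information that the output carries about the fading once the input is known. They find that this cost of tracking the fading cancels the diversity offered by extra transmit antennas. Here the relay's noise takes the place of the fading. The relay and the destination have independent views of the source, but the two views can be combined only if some relay noise is forwarded. We show that the resulting gain is at most a fixed multiple of the cost of tracking that noise.

Cover and El Gamal [3] introduced the cut-set bound and the decode-and-forward and compress-and-forward schemes, and found the capacity of the physically degraded channel. With independent noises, the cut-set bound lies strictly above these rates [4, Ch. 16]. El Gamal, Mohseni and Zahedi [5] bounded the minimum energy per bit within a constant factor. Wu and Özgür [6], Wu, Barnes and Özgür [7], Liu and Özgür [8], and Bai, Wu and Özgür [9] improved on the cut-set bound when the relay has a digital link to the destination. These papers also weigh the relay's usefulness against the noise it forwards. Talagrand's inequality is used for this purpose in [9], and was used earlier for interference channels by Polyanskiy and Wu [10].

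The closest work is that of El Gamal, Gohari and Nair [12], which follows [11]. It gives a single-letter upper bound for general relay channels, and shows that this bound is below the cut-set bound for every Gaussian channel with nonzero gains. The auxiliary variable in Lemma VII.2 below is theirs. For one relay, our bounds can also be obtained by applying Lemma VII.1 to their bound, and we do not claim numerically smaller values. What is added is a linear relation between gain and cost, the resulting exact capacities, and the extension to several relays, which [12] does not treat.

Chains of relays are considered in Section VI. Reznik, Kulkarni and Verdú [13] found the capacity of such chains when the noises are physically degraded. We treat independent noises, under a condition that can hold uniformly in the length of the chain.

## II. Preliminaries

The source, relay and destination are nodes $0$, $1$ and $2$. At time $i$,
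$$
Y_{1,i}=\sqrt a\,X_{0,i}+Z_{1,i},\qquad Y_{2,i}=\sqrt b\,X_{0,i}+\sqrt c\,X_{1,i}+Z_{2,i}.\tag{1}
$$
All signals are real, $a,b,c>0$, and the noises are independent standard normal variables. The codeword $X_0^n$ is a function of a uniformly distributed message $M$. The relay input $X_{1,i}$ is a function of $Y_1^{i-1}$. Logarithms are natural, and $\mathsf C(x)=\frac12\log(1+x)$.

The *individual power constraints* are
$$
\frac1n\sum_{i=1}^nE[X_{j,i}^2]\le1,\qquad j=0,1.\tag{2}
$$
Other power limits can be absorbed into the gains. The capacity under (2) is denoted by $C_{ind}$. The *sum power constraint* is
$$
\frac1n\sum_{i=1}^n\sum_jE[X_{j,i}^2]\le P,\tag{3}
$$
and the capacity under (3) is denoted by $C_{sum}(P)$. The *minimum energy per bit* is $\inf_{P>0}P\log2/C_{sum}(P)$.

Under (2), decode-and-forward achieves the rate [3]
$$
R_{df}=\max_{0\le\rho\le1}\min\left\{\mathsf C\big(a(1-\rho^2)\big),\ \mathsf C\big(b+c+2\rho\sqrt{bc}\big)\right\}.\tag{4}
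$$

Define the *tracking cost* of a code by
$$
A=I(Z_1^n;Y_2^n\mid M)=h(Y_2^n\mid M)-h(Z_2^n).
$$
It is the information that the destination receives about the relay's noise. As in [1],
$$
I(M;Y_2^n)=h(Y_2^n)-h(Z_2^n)-A.\tag{5}
$$

Two published facts are used in the converse proofs. The standard normal law is denoted by $\gamma$.

- **(F1)** [15] If $Z$ has law $\mu$ on $\mathbb R$, and $\tilde Z$ with law $\gamma$ is coupled to $Z$ monotonically, then $E[(Z-\tilde Z)^2]\le2D(\mu\|\gamma)$.
- **(F2)** [16] Let $S$ be a random vector with finite second moment, and let $Z$ be an independent standard normal vector. Then $t\mapsto I(S;\sqrt t\,S+Z)$ is concave on $[0,\infty)$ and vanishes at $0$.

All proofs are in Section VII.

## III. Relay Channels with Individual Constraints

The constraints (2) are in force in this section. For $0\le t<1$, let
$$
g(t)=(1-t)a+t(b+c)+\frac{t^2bc}{(1-t)a}.
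$$

**Proposition III.1.** If $a>b$, then $C_{ind}\le\mathsf C(g(t))$ for every $t\in[b/a,1)$.

The bound is tight when the minimizer of $g$ lies in the permitted interval.

**Proposition III.2.** If $a>b$ and
$$
(a-b)^3(a-c)\ge a^2bc,\tag{6}
$$
then
$$
C_{ind}=R_{df}=\mathsf C\left(\frac{\big(\sqrt{b(a-c)}+\sqrt{c(a-b)}\,\big)^2}{a}\right).\tag{7}
$$

The optimal inputs are Gaussian, with correlation coefficient
$$
\rho^*=\frac{\sqrt{(a-b)(a-c)}-\sqrt{bc}}{a}.
$$
Condition (6) is homogeneous, so it is unaffected when both powers are multiplied by the same factor. A simpler sufficient condition follows from it.

**Corollary III.1.** If $a\ge\frac32(b+c)$, then (7) holds.

The next result shows that the factor $\frac32$ cannot be replaced by a number less than one.

**Proposition III.3.** If $b<a<b+c$, then $C_{ind}>R_{df}$.

## IV. Relay Channels with a Sum Constraint

The constraint (3) is in force in this section.

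**Proposition IV.1.** If $bc\le a(a-b)$, then for every $P>0$,
$$
C_{sum}(P)=\mathsf C\left(\frac{a(b+c)}{a+c}\,P\right).
$$

Since $\mathsf C(x)/x$ increases to $\frac12$ as $x$ decreases to $0$, the low SNR limit follows.

**Corollary IV.1.** If $bc\le a(a-b)$, the minimum energy per bit is
$$
2\log2\cdot\frac{a+c}{a(b+c)}.
$$

Thus the decode-and-forward bound of [5] is exact for these gains. A *frequency-division* model is also studied in [5]. In that model the destination observes the pair
$$
Y_{2,i}=\big(\sqrt b\,X_{0,i}+Z_{2,i},\ \sqrt c\,X_{1,i}+Z'_{2,i}\big),
$$
with independent standard normal noises.

**Proposition IV.2.** Suppose $a>b$ and $b^2\le bc\le a^2-ab+b^2$. Then the minimum energy per bit of the frequency-division model is
$$
2\log2\cdot\frac{a+c-b}{ac}.
$$

## V. Discussion of Results for One Relay

The converse rests on the inequality
$$
I(M;Y_2^n)\le I(M;Y_1^n)+\frac{b}{a-b}\,A,\tag{8}
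$$
which holds for every code when $a>b$. The destination can learn more about the message than the relay does, but only by $b/(a-b)$ nats for each nat of relay noise that reaches it. By (5), each such nat uses up a nat of output entropy.

The two terms in (4) can already be traded against each other through $\rho$. Condition (6) says that, at the optimum, this trade is at least as favorable as any that (8) allows. When $a<b+c$, the second term of (4) has slack. Forwarding a little noise is then free, which explains Proposition III.3.

For an example, place the relay between the source and the destination, at a fraction $d$ of the distance from the source. Let power decay with the square of distance, so that $a:b:c=d^{-2}:1:(1-d)^{-2}$.

- With equal individual powers, at any SNR, decode-and-forward achieves capacity for $d\le0.456$ and does not for $0.47\le d<1$.
- Under a sum constraint, it achieves capacity for $d\le0.58$.
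- At $d=\frac12$, the minimum energy per bit is exactly $2/5$ of that of the direct link alone. The cut-set bound gives $9/25$.

The capacity is not determined here when (6) fails. In particular, we do not know the exact boundary of the set on which decode-and-forward is optimal. For $a>b$ it lies between the surface given by equality in (6) and the plane $a=b+c$.

## VI. Chains of Relays

Consider a source $0$, relays $1,\dots,L$, and a destination $L+1$. Node $k$ receives
$$
Y_{k,i}=\sqrt{\beta_k}\,S_{k,i}+Z_{k,i},\qquad S_{k,i}=\sum_{j<k}h_jX_{j,i},\tag{9}
$$
where $h_j,\beta_k>0$ and the noises are independent and standard normal. The input $X_{k,i}$ of relay $k$ is a function of $Y_k^{i-1}$. The constraint is (3), with the sum taken over $0\le j\le L$.

The power gain from node $j$ to a later node $k$ is $h_j^2\beta_k$. Gains have this product form when nodes lie on a line and attenuation is exponential in distance. As in [13], there are no backward links.

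Let $H_k=\sum_{j<k}h_j^2$ for $1\le k\le L+1$. For $1\le k\le L$, define
$$
w_k=\frac1{H_k}-\frac1{H_{k+1}},\qquad B_k=\sum_{m>k}\beta_m,\qquad s_k=\frac{B_k}{\beta_k}.
$$
Also let
$$
w_{L+1}=\frac1{H_{L+1}},\qquad \mathcal E=\sum_{k=1}^{L+1}\frac{w_k}{\beta_k}.
$$

**Proposition VI.1.** If
$$
w_ks_k^2\le w_{k+1}(1-s_k)\qquad\text{for }1\le k\le L,\tag{10}
$$
then $C_{sum}(P)=\mathsf C(P/\mathcal E)$ for every $P>0$. The minimum energy per bit is $2\mathcal E\log2$.

The capacity is achieved by decoding the message at the relays in order. Each part of the signal is beamformed by all the nodes that already know it.

The next corollary treats equally spaced nodes. It shows that an attenuation by a factor of four per hop (about 6 dB) suffices for a chain of any length.

**Corollary VI.1.** Suppose the power gain from node $j$ to node $k>j$ is $r^{-(k-j-1)}$, with $r\ge4$. Then for every $L$ and $P$, $C_{sum}(P)=\mathsf C(P/\mathcal E)$ with
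$$
\mathcal E=1+\sum_{k=2}^{L+1}\frac{r^{k-2}(r-1)^2}{r^k-1}.
$$

## VII. Proofs

By Fano's inequality, each converse follows from a bound on the mutual information between $M$ and the destination's output, valid for all $n$ and all codes.

### A. Two lemmas

The first lemma compares a weak observation having fresh noise with a stronger observation whose noise may depend on side information.

**Lemma VII.1.** Let $M$ take finitely many values, let $S$ be real, and let $V$ be any random vector. Let $Z$ be standard normal and independent of $(M,S)$. Let $Z'$ be standard normal and independent of $(M,S,V)$. For $0<s<1$,
$$
I(M;\sqrt s\,S+Z'\mid V)\le I(M;S+Z\mid V)+\frac{s}{1-s}\,I(Z;V\mid M,S).
$$

*Proof.* Assume the last term is finite. Since $Z$ is independent of $(M,S)$,
$$
I(Z;V\mid M,S)=E\big[D(P_{Z|M,S,V}\|\gamma)\big].
$$
Apply (F1) conditionally on $(M,S,V)$. This gives a standard normal variable $\tilde Z$, independent of $(M,S,V)$, such that $\Delta=\tilde Z-Z$ satisfies
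$$
E[\Delta^2]\le2I(Z;V\mid M,S).
$$
Let $N$ be standard normal and independent of everything else, and put
$$
N'=N+\sqrt{\tfrac{s}{1-s}}\,\Delta,\qquad Y'=\sqrt s\,(S+Z)+\sqrt{1-s}\,N'.
$$
Then $Y'=\sqrt s\,S+\big(\sqrt s\,\tilde Z+\sqrt{1-s}\,N\big)$. The term in parentheses is standard normal and independent of $(M,S,V)$. Hence $(M,V,Y')$ has the same law as $(M,V,\sqrt s\,S+Z')$.

Since $Y'$ is a function of $(S+Z,N')$,
$$
I(M;Y'\mid V)\le I(M;S+Z\mid V)+I(M;N'\mid V,S+Z).
$$
The variable $N'$ depends on $(M,V,S+Z)$ only through $\Delta$. Therefore
$$
I(M;N'\mid V,S+Z)\le I(\Delta;N')\le\frac{s}{2(1-s)}E[\Delta^2],
$$
where the last step is the capacity bound for the Gaussian channel. ∎

**Lemma VII.2.** Let $M$ take finitely many values, let $\Theta$ be a random vector, and let $S^n$ be a function of $(M,\Theta)$. Let $Z^n$, $Z'^n$ and $Z''^n$ be standard normal vectors, independent of one another and of $(M,\Theta)$. Put $Y_i=S_i+Z_i$, and let $X_i$ be a function of $Y^{i-1}$. For $0<s<1$, let either
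$$
J_i=\sqrt s\,S_i+X_i+Z'_i\qquad\text{or}\qquad J_i=\big(\sqrt s\,S_i+Z'_i,\ X_i+Z''_i\big)
$$
for all $i$. Then
$$
I(M;J^n)\le I(M;Y^n)+\frac{s}{1-s}\,I(\Theta,Z^n;J^n\mid M).
$$

*Proof.* Following [12], let $V_i=(Y^{i-1},J_{i+1}^n)$. The differences $I(M;Y^{i-1},J_i^n)-I(M;Y^i,J_{i+1}^n)$ telescope, so
$$
I(M;J^n)-I(M;Y^n)=\sum_{i=1}^n\big[I(M;J_i\mid V_i)-I(M;Y_i\mid V_i)\big].
$$
The input $X_i$ is a function of $V_i$, and $(Z'_i,Z''_i)$ is independent of $(M,S_i,V_i)$. For either form of $J_i$ it follows that
$$
I(M;J_i\mid V_i)=I(M;\sqrt s\,S_i+Z'_i\mid V_i).
$$
By Lemma VII.1, the $i$th term of the sum is at most $\frac{s}{1-s}I(Z_i;V_i\mid M,S_i)$.

The triple $(M,S_i,V_i)$ is a function of $(M,\Theta,Z^{i-1},J^n)$, and $Z_i$ is independent of $(M,\Theta,Z^{i-1})$. Hence
$$
I(Z_i;V_i\mid M,S_i)\le I(Z_i;M,\Theta,Z^{i-1},J^n)=I(Z_i;J^n\mid M,\Theta,Z^{i-1}).
$$
The right side sums to $I(Z^n;J^n\mid M,\Theta)$, which is at most $I(\Theta,Z^n;J^n\mid M)$. ∎

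Take $\Theta$ constant, $S=\sqrt a\,X_0$, $X=\sqrt c\,X_1$ and $s=b/a$. Lemma VII.2 then gives (8), for both (1) and the frequency-division model.

### B. Proofs for Section III

*Proof of Proposition III.1.* Given a code, let $\rho=\frac1n\sum_iE[X_{0,i}X_{1,i}]$, so $|\rho|\le1$. By (5), the Gaussian bound on entropy, and Jensen's inequality,
$$
I(M;Y_2^n)\le n\,\mathsf C\big(b+c+2\rho\sqrt{bc}\big)-A.\tag{11}
$$
Since $X_{1,i}$ is a function of $Y_1^{i-1}$,
$$
h(Y_1^n)\le\sum_ih\big(Y_{1,i}-\rho\sqrt a\,X_{1,i}\big).
$$
By (2), $\frac1n\sum_iE[(X_{0,i}-\rho X_{1,i})^2]\le1-\rho^2$. Thus $I(M;Y_1^n)\le n\,\mathsf C(a(1-\rho^2))$, and (8) gives
$$
I(M;Y_2^n)\le n\,\mathsf C\big(a(1-\rho^2)\big)+\frac{b}{a-b}A.\tag{12}
$$
Add $t$ times (11) to $1-t$ times (12). The coefficient of $A$ is nonpositive because $t\ge b/a$. By concavity of $\mathsf C$,
$$
\frac1nI(M;Y_2^n)\le\mathsf C\Big((1-t)a(1-\rho^2)+t\big(b+c+2\rho\sqrt{bc}\big)\Big).
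$$
The maximum of the argument over all real $\rho$ is $g(t)$. ∎

*Proof of Proposition III.2.* Condition (6) and $a>b$ imply $a>c$. With $u=1-t$,
$$
g(t)=\frac{(a-b)(a-c)}{a}\,u+\frac{bc}{a\,u}+b+c-\frac{2bc}{a}.
$$
This is minimized at $u^*=\sqrt{bc/((a-b)(a-c))}$, and the minimum $g^*$ is the argument of $\mathsf C$ in (7). Condition (6) is equivalent to $u^*\le1-b/a$. Proposition III.1 therefore gives $C_{ind}\le\mathsf C(g^*)$.

Since $u^*<1$, we have $\rho^*>0$. Direct substitution gives
$$
a(1-\rho^{*2})=b+c+2\rho^*\sqrt{bc}=g^*.
$$
In particular $\rho^*<1$, and (4) gives $R_{df}\ge\mathsf C(g^*)$. ∎

*Proof of Corollary III.1.* By homogeneity take $a=1$, so that (6) reads $(1-b)^3(1-c)\ge bc$. By monotonicity in $c$ it suffices to take $c=\frac23-b$. Then
$$
3\big[(1-b)^3(1-c)-bc\big]=(1+b)^2(1-2b)^2-b^3(7b-4).
$$
This is nonnegative, because $(1+b)^2\ge9b^3$ on $[0,\frac23]$ and $9(1-2b)^2\ge7b-4$ for all $b$. ∎

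*Proof of Proposition III.3.* Here $R_{df}=\mathsf C(a)$, attained with independent inputs. In the binning scheme of [3], the destination first decodes the relay's codeword, treating the source as noise. This is possible at any rate below $\mathsf C(b+c)-\mathsf C(b)$. The bin index needs only the rate $\mathsf C(a)-\mathsf C(b)$. The relay can therefore send additional data at any rate below $\delta=\mathsf C(b+c)-\mathsf C(a)>0$.

Precede this scheme by a phase that occupies a fraction $\epsilon$ of the time. In this phase the relay is silent and the source sends a Gaussian codeword. The relay quantizes its observation using the test channel $\hat Y=Y_1+N$, where $N$ is normal with variance $b/a$. The quantizer has the finite rate $Q=I(Y_1;\hat Y)$. If $\epsilon Q<(1-\epsilon)\delta$, its index can be delivered as the additional data.

As in compress-and-forward [3], the first phase then supports the rate
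$$
I(X_0;\hat Y,Y_2)=\mathsf C\left(a+\frac{b^2}{a+b}\right)>\mathsf C(a).
$$
The overall rate thus exceeds $\mathsf C(a)$. ∎

### C. Proofs for Section VI

*Proof of Proposition VI.1.* Condition (10) implies $s_k<1$. In particular, $\beta_1>\dots>\beta_{L+1}$. The converse has three steps.

*Step 1: a bound at each node.* Omitting the time index, define
$$
T_k=S_k-\frac{H_k}{h_k}X_k\quad(1\le k\le L),\qquad T_{L+1}=S_{L+1}.
$$
For $1\le k\le L$,
$$
\frac{S_k^2}{H_k}+X_k^2=\frac{S_{k+1}^2}{H_{k+1}}+w_kT_k^2.
$$
Summing these identities and using $S_1^2/H_1=X_0^2$ gives
$$
\sum_{j=0}^LX_j^2=\sum_{k=1}^{L+1}w_kT_k^2.
$$
Hence the numbers $q_k=\frac1n\sum_iE[T_{k,i}^2]$ satisfy
$$
\sum_{k=1}^{L+1}w_kq_k\le P.\tag{13}
$$

Let $A_k=I(S_k^n;Y_k^n\mid M)=h(Y_k^n\mid M)-h(Z_k^n)$ be the tracking cost at node $k$. The variable $\sqrt{\beta_k}\,T_{k,i}+Z_{k,i}$ differs from $Y_{k,i}$ by a function of $Y_k^{i-1}$, and $Z_{k,i}$ is independent of $T_{k,i}$. The Gaussian bound on entropy and Jensen's inequality give
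$$
I(M;Y_k^n)\le n\,\mathsf C(\beta_kq_k)-A_k,\qquad1\le k\le L+1.\tag{14}
$$

*Step 2: comparison with the destination.* Fix $k\le L$. For $m>k$, let $\tilde Y_m=\sqrt{\beta_m}\,S_{k+1}+Z_m$. Then
$$
Y_m=\tilde Y_m+\sqrt{\beta_m}\sum_{k<j<m}h_jX_j.
$$
By induction on $m$, the output $Y_{L+1}^n$ is a function of $(\tilde Y_m^n)_{m>k}$. Combine these observations into
$$
J=\sum_{m>k}\sqrt{\beta_m/B_k}\;\tilde Y_m=\sqrt{B_k}\,S_{k+1}+Z',
$$
where $Z'$ is standard normal. The components of $(\tilde Y_m)_{m>k}$ orthogonal to this combination are pure noise, independent of $(M,J^n)$. Hence
$$
I(M;Y_{L+1}^n)\le I(M;J^n).
$$

Apply Lemma VII.2 with
$$
\Theta=(Z_1^n,\dots,Z_{k-1}^n),\quad S=\sqrt{\beta_k}\,S_k,\quad Z=Z_k,\quad X=\sqrt{B_k}\,h_kX_k,\quad s=s_k.
$$
Since $S_{k+1}^n$ is a function of $(M,\Theta,Z_k^n)$, the cost term in the lemma equals $I(S_{k+1}^n;J^n\mid M)$. Apply (F2) conditionally on $M$. Because $B_k\ge\beta_{k+1}$, the cost term is at most $(B_k/\beta_{k+1})A_{k+1}$. With (14), this gives
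$$
I(M;Y_{L+1}^n)\le n\,\mathsf C(\beta_kq_k)-A_k+K_kA_{k+1},\qquad K_k=\frac{s_k}{1-s_k}\cdot\frac{B_k}{\beta_{k+1}}.\tag{15}
$$

*Step 3: cancellation of the costs.* Let $\lambda_k=w_k/\beta_k$, so that $\sum_k\lambda_k=\mathcal E$. Condition (10) is equivalent to $\lambda_kK_k\le\lambda_{k+1}$.

Multiply (15) by $\lambda_k$ for $k\le L$, multiply (14) for $k=L+1$ by $\lambda_{L+1}$, and add. Every $A_k$ has a nonpositive coefficient in the sum. By concavity of $\mathsf C$ and (13),
$$
\frac1nI(M;Y_{L+1}^n)\le\sum_{k=1}^{L+1}\frac{\lambda_k}{\mathcal E}\,\mathsf C(\beta_kq_k)\le\mathsf C(P/\mathcal E).
$$

*Achievability.* Xie and Kumar [14] show that, for jointly Gaussian inputs meeting the power constraint, decode-and-forward achieves
$$
\min_{1\le k\le L+1}I(X_0,\dots,X_{k-1};Y_k\mid X_k,\dots,X_L).
$$
Set $1/\beta_0=0$. Let $U_1,\dots,U_{L+1}$ be independent centered normal variables with variances $(P/\mathcal E)(1/\beta_m-1/\beta_{m-1})$, and let
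$$
X_j=h_j\sum_{m>j}\frac{U_m}{H_m}.
$$
The total power is $\sum_m\operatorname{Var}(U_m)/H_m$, which equals $P$ by summation by parts.

Conditioning on $X_k,\dots,X_L$ is equivalent to conditioning on $U_{k+1},\dots,U_{L+1}$. The remaining part of $S_k$ is $U_1+\dots+U_k$, with variance $P/(\mathcal E\beta_k)$. Every term in the minimum therefore equals $\mathsf C(P/\mathcal E)$. The energy per bit is obtained by letting $P\to0$. ∎

*Proof of Corollary VI.1.* Take $h_j^2=r^j$ and $\beta_k=r^{1-k}$. Then $s_k\le1/(r-1)$, so
$$
\frac{s_k^2}{1-s_k}\le\frac1{(r-1)(r-2)}.
$$
Also $w_k=r^k/(H_kH_{k+1})$ for $k\le L$. With $H_{L+2}=H_{L+1}+r^{L+1}$, the weight $w_{L+1}$ is at least the value given by this formula. Since $H_{k+2}=r^2H_k+r+1$ and $H_k\ge1$,
$$
\frac{w_{k+1}}{w_k}\ge\frac{rH_k}{H_{k+2}}\ge\frac{r}{r^2+r+1}.
$$
Thus (10) holds if $r(r-1)(r-2)\ge r^2+r+1$, which is true for $r\ge4$. The expression for $\mathcal E$ follows from $\mathcal E=\sum_k(1/\beta_k-1/\beta_{k-1})/H_k$. ∎

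### D. Proofs for Section IV

*Proof of Proposition IV.1.* Channel (1) is the case $L=1$ of (9), with $h_0=1$, $h_1^2=c/b$, $\beta_1=a$ and $\beta_2=b$. Then
$$
w_1=\frac{c}{b+c},\qquad w_2=\frac{b}{b+c},\qquad s_1=\frac ba,\qquad \mathcal E=\frac{a+c}{a(b+c)}.
$$
Condition (10) becomes $bc\le a(a-b)$. ∎

*Proof of Proposition IV.2.* Suppose a code uses powers $P_0$ and $P_1$, with $P_0+P_1\le P$. Using $\mathsf C(x)\le x/2$, the analog of (5) and inequality (8) give
$$
I(M;Y_2^n)\le\frac n2(bP_0+cP_1)-A,\qquad I(M;Y_2^n)\le\frac n2aP_0+\frac{b}{a-b}A.
$$
Let $t=a/(a+c-b)$. The hypotheses say that $b/a\le t\le1$, and $tb+(1-t)a=tc$. Combining the two bounds with weights $t$ and $1-t$ gives $C_{sum}(P)\le tcP/2$.

Decode-and-forward achieves $\min\{\mathsf C(aP_0),\ \mathsf C(bP_0)+\mathsf C(cP_1)\}$ [3], [5]. Take $P_0=tcP/a$ and $P_1=P-P_0$. Then $aP_0=bP_0+cP_1=tcP$, so this rate is $tcP/2+o(P)$ as $P\to0$. The minimum energy per bit is therefore $2\log2/(tc)$. ∎
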